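\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Q}{\mathcal{Q}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Existence and uniqueness of transonic shock solutions in slender three dimensional de Laval nozzles of arbitrary shape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the complete nozzle flow of Courant and Friedrichs for the three dimensional steady full Euler system in slender de Laval nozzles. The gas enters at subsonic speed, crosses a sonic surface at the throat, and returns to subsonic speed through a shock whose position is determined by the receiver pressure. The cross sections are arbitrary smooth domains whose area and shape may change by any amount along the nozzle. No symmetry, no closeness to a cone or a cylinder, and no compatibility condition at the shock or the exit is assumed. The front moves strictly upstream as the receiver pressure rises. If $\e$ is the width of the nozzle, the quasi-one-dimensional theory gives the pressure and the shock position with an error $O(\e^2)$, and the solution is unique in a neighborhood of the quasi-one-dimensional flows whose size does not depend on $\e$. The proof combines a Clebsch decomposition, a cancellation that keeps the singularity at the foot of the shock out of the entropy, and elliptic estimates that are uniform in the length of the subsonic region.
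\end{abstract}

\section{Introduction and main results}

This paper is concerned with the flow through a de Laval nozzle described by Courant and Friedrichs \cite[Chapter V]{cf48}. Gas leaves a reservoir at subsonic speed, becomes sonic at the throat and supersonic in the widening part, and is returned to subsonic speed by a shock whose place is dictated by the receiver pressure $P_e$. This picture comes from the hydraulic (quasi-one-dimensional) approximation and from radial flows in a cone. The question is whether it is realized, in a nozzle without symmetry, by the three dimensional steady Euler system
\begin{equation}\label{euler}
\dv(\rho\bu)=0,\qquad \dv(\rho\bu\otimes\bu)+\nabla P=0,\qquad \dv(\rho B\bu)=0 .
\end{equation}
Here $\bu=(u_1,\bu')$, $\rho$ and $P$ are the velocity, density and pressure. The gas is polytropic with exponent $\gamma>1$. The entropy $s$, the sound speed $c$ and the Bernoulli quantity $B$ are given by
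\[
P=\tfrac1\gamma e^{(\gamma-1)s}\rho^\gamma,\qquad c^2=\gamma P/\rho,\qquad B=\tfrac12|\bu|^2+\tfrac{c^2}{\gamma-1}.
\]

For the quasi-one-dimensional model we refer to \cite{cf48,egm84,liu82} and to the recent paper \cite{os26}. The multidimensional theory has developed around two explicit solutions. The first is the plane shock in a straight duct, whose position is arbitrary. Its perturbations were studied for potential flows in \cite{chf03,xy05}. For \eqref{euler}, Chen \cite{chen08} and Chen and Yuan \cite{cy08} fixed a point of the front and prescribed the exit pressure up to a constant. Fang and Xin \cite{fx21} located the shock in an almost flat two dimensional nozzle by a solvability condition. See \cite{fg21} for axisymmetric flows, \cite{fgx25} for uniqueness in two dimensions, and \cite{wy26} for a rectangular duct with a small external force.

The second is the radial shock in a sector or a cone. Li, Xin and Yin \cite{lxy13} proved its stability in two dimensions under perturbations of the wall and the exit pressure. Axisymmetric perturbations were treated in \cite{lxy10,park,wxx}, and a non-isentropic potential model in \cite{bf11}. For \eqref{euler} without symmetry, Liu, Xu and Yuan \cite{lxy16} obtained stability in a spherical shell under a condition on the background. The closest work to ours is that of Weng and Xin \cite{wx23}. They proved the stability of every cylindrical transonic shock under three dimensional perturbations of the supersonic inflow and the exit pressure, and Weng \cite{w25} extended this to a hemispherical shell. In these two papers the walls are flat, and compatibility conditions make the flow smooth up to the foot of the shock. For curved walls the velocity is only expected to be H\"older continuous there, and \cite{wx23} identifies the resulting lack of control of the streamlines as the remaining obstacle.

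In these works the incoming flow is already supersonic. Smooth passage through the sonic speed has been studied separately: see \cite{kuz02,wangxin} in two dimensions, and \cite{wx24} for a three dimensional cylinder with an external force. To our knowledge the whole flow, from the reservoir to the receiver, has not been constructed for \eqref{euler} in a three dimensional nozzle without symmetry. We construct it for slender nozzles of arbitrary shape, which is the regime that the hydraulic theory is meant to describe.

Let $E_z$, $-1\le z\le1$, be bounded connected smooth domains in $\mathbb R^2$ that depend smoothly on $z$. This means that their closures are the images of one such closure under a smooth family of embeddings. They need not be convex or simply connected. The nozzle is
\[
\Omega_\e=\{x=(z,\e Y):\ -1<z<1,\ Y\in E_z\}.
\]
We assume that it begins with a straight piece, $E_z=E$ for $z$ near $-1$, and normalize $|E|=1$. The area $A(z)=|E_z|$ has a throat at $z=0$:
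\begin{equation}\label{area}
A>A(0)\ \text{ on }[-1,0),\qquad A''(0)>0,\qquad A'>0\ \text{ on }(0,1].
\end{equation}
At the inlet we prescribe the state of the reservoir and the direction of the flow. In suitable units the boundary conditions are
\begin{align}
&B=\tfrac1{\gamma-1},\quad s=0,\quad \bu'=0\quad\text{on }z=-1,\qquad \bu\cdot\mathbf n=0\quad\text{on the wall},\label{bc}\\
&P=P_e\quad\text{on }z=1,\label{exit}
\end{align}
where $\mathbf n$ is the normal to the wall. The mass flux is not prescribed.

We recall the hydraulic solution. When $B=\frac1{\gamma-1}$ and $|\bu|=q$, one has
\begin{equation}\label{thermo}
c^2=1-\tfrac{\gamma-1}2q^2,\qquad \rho=e^{-s}\varrho(q),\qquad P=e^{-s}\mathsf p(q),\qquad\text{where } \varrho=c^{\frac2{\gamma-1}},\quad \mathsf p=\tfrac1\gamma\varrho^\gamma .
\end{equation}
The function $j(q)=q\varrho(q)$ satisfies $j'=\varrho(1-M^2)$, where $M=q/c$, and has a nondegenerate maximum at $c_*=(2/(\gamma+1))^{1/2}$. By \eqref{area} and the Morse lemma, the equation $A(z)j(q^-)=A(0)j(c_*)$ has a smooth solution $q^-(z)$ that is subsonic for $z<0$ and supersonic for $z>0$, with $(q^-)'(0)>0$. Behind a normal shock at $z=\sigma\in(0,1]$, the entropy $\bar s(\sigma)$ and the subsonic speed $q^+_\sigma(z)$ are given by
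\begin{equation}\label{hyd}
e^{\bar s(\sigma)}=\frac{j(c_*^2/q^-(\sigma))}{j(q^-(\sigma))},\qquad j(q_\sigma^+(z))=e^{\bar s(\sigma)}j(q^-(z)).
\end{equation}
This also defines $q_\sigma^+$ slightly to the left of $\sigma$. The exit pressure is
\[
\mathcal P_0(\sigma)=e^{-\bar s(\sigma)}\mathsf p(q^+_\sigma(1))=\frac{A(0)j(c_*)}{A(1)}\,\frac{c^2(q)}{\gamma q}\Big|_{q=q_\sigma^+(1)}.
\]
Since $M^2$ is strictly convex in $\log q$, the Mach numbers $M_\pm$ at the shock satisfy $d\bar s/d\log q^-=M_-^2+M_+^2-2>0$. Hence $\bar s>0$, $\bar s'>0$ and $\mathcal P_0'<0$. The hydraulic theory thus predicts exactly one shock position for each $P_e\in(\mathcal P_0(1),\mathcal P_0(0+))$.

The transverse motion is described by the solution $\chi(z,Y)$ of
\[
\Delta_Y\chi=A'/A\ \text{ in }E_z,\qquad \p_\nu\chi=V_z\ \text{ on }\p E_z,\qquad \int_{E_z}\chi\,dY=0,
\]
where $V_z$ is the outward normal velocity of $\p E_z$ as $z$ varies. The field $(1,\e\nabla_Y\chi)$ is tangent to the wall, and $A^{-1}(1,\e\nabla_Y\chi)$ is divergence free. The flow of $\nabla_Y\chi$ gives diffeomorphisms $\Psi_z:\overline E\to\overline{E_z}$ with $\det\nabla\Psi_z=A(z)$. We use $(z,y)\in(-1,1)\times E$ as coordinates on $\Omega_\e$ through $x=(z,\e\Psi_z(y))$.

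A shock front is written as
\[
\mathcal S=\{z=\sigma+\e\xi(y)\},\qquad \xi\in C^1(\overline E),\quad \int_E\xi\,dy=0,
\]
so that $\sigma$ is its mean position. Let $\bN=\nabla_x(z-\e\xi(y))$, and let $\Omega^-$ and $\Omega^+$ be the regions ahead of and behind $\mathcal S$. A \emph{transonic shock solution} consists of a front and solutions of \eqref{euler} in $\Omega^\pm$, of class $C^1(\overline{\Omega^-})$ and $C^1(\Omega^+)\cap C(\overline{\Omega^+})$, with $\rho,P>0$, that satisfy \eqref{bc}, \eqref{exit} and
\begin{equation}\label{rh}
[\rho\bu\cdot\bN]=0,\qquad[\rho(\bu\cdot\bN)\bu+P\bN]=0,\qquad[B]=0,\qquad[s]>0\quad\text{on }\mathcal S .
\end{equation}

The flow ahead of the shock does not depend on $P_e$. It is provided by the following lemma, proved in the Appendix.

\begin{lemma}\label{upstream}
For small $\e$, the problem \eqref{euler}, \eqref{bc} has a solution in all of $\Omega_\e$ with $s=0$, $B=\frac1{\gamma-1}$ and velocity $\bu^-=\nabla_x\phi^-$ such that, in the variables $(z,y)$,
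\begin{equation}\label{up}
\Big\|\phi^--\int_{-1}^zq^-\Big\|_{C^8}+\|\bu^--q^-(1,\e\nabla_Y\chi)\|_{C^8}\le C\e^2 .
\end{equation}
For each compact $I\subset(0,1)$ there is $\delta>0$ with the following property. If $\sigma\in I$ and $\e,\|\xi\|_{C^1}\le\delta$, then this is the only $C^1(\overline{\Omega^-})$ solution of \eqref{euler}, \eqref{bc} in $\Omega^-$ with $|\bu-q^-\mathbf e_1|\le\delta$.
\end{lemma}

By \eqref{up}, this flow passes from subsonic to supersonic speed across a single graph $z=O(\e^2)$. In \eqref{dist} below we define the distance $\mathbf d$ from a transonic shock solution to the hydraulic flow with the same $\sigma$. It uses the maximum norm ahead of the shock. For the slope of the front and the velocity behind it, it uses a weighted $C^{1,\alpha}$ norm with $\e$ as the unit of length. Our main result is the following.

\begin{theorem}\label{existence}
Assume \eqref{area}. Let $\alpha\in(0,1)$, $\beta=\frac{1+\alpha}2$ and $I=[\sigma_1,\sigma_2]\subset(0,1)$, and let $\mathcal I$ be a compact subinterval of $(\mathcal P_0(\sigma_2),\mathcal P_0(\sigma_1))$. There are $\e_0,\delta_0,C>0$, depending only on $\gamma$, $\alpha$, $I$, $\mathcal I$ and the family $E_z$, such that for $0<\e<\e_0$ and $P_e\in\mathcal I$ there exists a transonic shock solution with the following properties.
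\begin{enumerate}[(1)]
\item In $\Omega^-$ it is the flow of Lemma \ref{upstream}, and in $\Omega^+$ it is subsonic. The front meets the wall orthogonally, and
\[
\xi\in C^{1,\beta}(\overline E)\cap C^{2,\alpha}(E),\quad (\rho,\bu,P)\in C^{\beta}(\overline{\Omega^+})\cap C^{1,\alpha}(\Omega^+),\quad \nabla s,\ \curl\bu\in C^\alpha(\overline{\Omega^+}).
\]
\item Write the front as $z=f(y;P_e)$ and let $\bar\sigma=\mathcal P_0^{-1}(P_e)$. Then
\[
\sup_E|f-\bar\sigma|+\sup_{\Omega^+}\Big(|\bu-q^+_{\bar\sigma}(1,\e\nabla_Y\chi)|+|s-\bar s(\bar\sigma)|+|P-e^{-\bar s(\bar\sigma)}\mathsf p(q^+_{\bar\sigma})|\Big)\le C\e^2 .
\]
\item If $P_e<\hat P_e$ belong to $\mathcal I$, then for every $y\in\overline E$,
\[
C^{-1}(\hat P_e-P_e)\le f(y;P_e)-f(y;\hat P_e)\le C(\hat P_e-P_e).
\]
\item It is the only transonic shock solution with exit pressure $P_e$ for which $\sigma\in I$ and $\mathbf d\le\delta_0$.
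\end{enumerate}
\end{theorem}

\begin{remark}
Since $I$ is arbitrary, $\mathcal I$ can be any compact part of the pressure range predicted by the hydraulic theory. The area ratio, the deformation of the sections and the strength of the shock are unrestricted, and $\e$ is the only small parameter. The theorem does not cover nozzles that are not slender, or shocks tending to the throat or the exit.
\end{remark}

\begin{remark}
Our solution has $\mathbf d=O(\e)$, while $\delta_0$ is independent of $\e$. Competitors in (4) may have velocity gradients of order $\delta_0/\e$, so their streamlines may wind around the nozzle a number of times of order $\delta_0/\e$. We do not claim uniqueness outside this class.
\end{remark}

\begin{remark}
The condition $A'>0$ serves only to define the hydraulic flows and to give $\mathcal P_0'<0$. Theorem \ref{main} below, in which $\sigma$ is prescribed, holds with the same proof if it is replaced by $A>A(0)$ on $(0,1]$ and $A(z)>e^{\bar s(\sigma)}A(0)$ for $\sigma\in I$, $z\ge\sigma$. As $\mathcal P_0'$ has the sign of $-A'$, each such hydraulic shock with $A'(\sigma)\ne0$ yields an exact solution with the same exit pressure. So the multiple steady states of the hydraulic model (cf.\ \cite{egm84,fx21}) persist in three dimensions.
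\end{remark}

We now explain the main points of the proof. When $\e$ is the unit of length, the subsonic region is a slowly varying duct of length of order $1/\e$. This leads to three difficulties.

First, the limit problem near the front is the plane shock in a straight duct, which does not determine the position. We therefore prescribe $\sigma$ and treat the exit pressure as an unknown constant, as in \cite{chen08,cy08}. The constant is fixed by the balance of mass, as the shock position is in \cite{fx21,wy26}. We prove that the resulting function $\mathcal P_\e(\sigma)$ differs from $\mathcal P_0$ by $O(\e^2)$ in the Lipschitz norm, and then invert it.

Second, on a curved wall the velocity gradient is expected to blow up logarithmically at the foot of the shock \cite{oz60}. The entropy depends on the slope of the front, so it could carry this singularity along the whole wall. This does not happen. The singular component of the slope enters the entropy only through its square, or with a factor that vanishes on the wall, and it vanishes there itself. With one more derivative along the foot, this puts the entropy in $C^{1,\alpha}$ up to the wall (Lemma \ref{entropy}). The singularity of the velocity then stays at the edge, and it is integrable along streamlines.

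Third, transport over a length $1/\e$ can amplify gradients by a factor $e^{C/\e}$. We use the classical Clebsch representation $\bu=\nabla\phi+\tau\nabla s$ (see \cite{serrin}) instead of the deformation-curl decomposition of \cite{wx23}. It expresses the vorticity through the variation of the entropy, which is quadratically small. For uniqueness, we show that the elliptic influence of the downstream flow on the front decays faster than transport can amplify vorticity. The overall scheme follows \cite{wx23}: the vortical part is removed, a potential is introduced, and an iteration bounded in a strong norm is shown to contract in a weaker one. The front is recovered from the continuity of the potential, as in \cite{bf11,chf03}.

The paper is arranged as follows. In Section \ref{reformulation} we reduce the subsonic problem to a fixed cylinder and deduce Theorem \ref{existence} from Theorem \ref{main}. The latter is proved in Section \ref{proof}. The Appendix contains the proof of Lemma \ref{upstream}.

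\section{The reformulation of the transonic shock problem}\label{reformulation}

From now on $\sigma\in I$, and constants are independent of $\sigma$ and $\e$. The flow ahead of the front is $\bu^-$, and $(\bu,s)$ denotes the flow behind it.

\subsection{The Clebsch decomposition of the steady Euler equations}

The quantity $B$ is continuous across the front and constant on streamlines. We may thus use \eqref{thermo} in $\Omega^+$. Since $\mathsf p'=-j$, the system \eqref{euler} takes Crocco's form
\begin{equation}\label{crocco}
\dv(\varrho(|\bu|)\bu)=0,\qquad\bu\cdot\nabla s=0,\qquad\curl\bu\times\bu=\tfrac{c^2}\gamma\nabla s .
\end{equation}
By the edges of $\Omega^+$ we mean the curves where the wall meets the front and the exit.

\begin{lemma}\label{clebsch}
Let $\bu\in C(\overline{\Omega^+})$ be $C^1$ up to the boundary away from the edges. Assume that every streamline in $\Omega^+$, followed backward, reaches the interior of $\mathcal S$ transversally. Let $s,\tau\in C^1(\overline{\Omega^+})$ satisfy
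\[
\bu\cdot\nabla s=0,\qquad\bu\cdot\nabla\tau=c^2/\gamma,\qquad\tau|_{\mathcal S}=0 .
\]
Then the following statements are equivalent:
\begin{enumerate}[(1)]
\item the last equation in \eqref{crocco} holds, and $\bu-\bu^-$ is normal to $\mathcal S$;
\item $\bu=\nabla\phi+\tau\nabla s$ for some $\phi\in C^1(\overline{\Omega^+})$ with $\phi-\phi^-$ constant on $\mathcal S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mathbf V=\bu-\tau\nabla s$. Its curl, $\curl\bu-\nabla\tau\times\nabla s$, is continuous away from the edges, and $\curl\mathbf V\times\bu=\curl\bu\times\bu-\frac{c^2}\gamma\nabla s$. Also $\mathbf V=\bu$ on $\mathcal S$. Hence (2) implies (1).

If (1) holds, then $\curl\mathbf V$ is parallel to $\bu$. Slide a closed $C^1$ curve in $\Omega^+$ back to $\mathcal S$ along streamlines. The flux of $\curl\mathbf V$ through the swept surface is zero. Stokes' theorem applies, by approximating $s$ and $\tau$ in $C^1$. So the circulation of $\mathbf V$ along the curve equals that of $\nabla\phi^-$ along a closed curve in $\mathcal S$, which is zero. This gives (2).
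\end{proof}

\subsection{The Rankine--Hugoniot conditions and the exit condition as flux conditions}

Let $q=|\bu^-|$ and $q_N=\bu^-\cdot\bN/|\bN|$. Across a shock the tangential velocity is continuous. The normal velocity behind it is given by Prandtl's relation \cite{cf48},
\[
q_Nq_N^+=c_*^2-\tfrac{\gamma-1}{\gamma+1}(q^2-q_N^2),
\]
and conservation of mass gives the entropy
\[
\Sigma(q,q_N)=\log\frac{\varrho\big(((q_N^+)^2+q^2-q_N^2)^{1/2}\big)\,q_N^+}{\varrho(q)\,q_N}.
\]
This function is smooth in a full neighborhood of $(q^-(\sigma),q^-(\sigma))$, and its value at that point is $\bar s(\sigma)$. For fixed tangential velocity, the normal component of $\varrho(|\bu|)\bu$ is strictly increasing in the normal velocity as long as $\bu$ is subsonic. So for states close to the hydraulic ones, with $B=\frac1{\gamma-1}$, the conditions \eqref{rh} are equivalent to
\begin{equation}\label{rh2}
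(\bu-\bu^-)\times\bN=0,\qquad s=\Sigma(q,q_N),\qquad\varrho(|\bu|)\bu\cdot\bN=e^s\varrho(|\bu^-|)\bu^-\cdot\bN .
\end{equation}

At the exit write $P_e=e^\lambda\mathcal P_0(\sigma)$. Define $q_e(\lambda)$ by $\mathsf p(q_e)=e^\lambda\mathsf p(q_\sigma^+(1))$, and set
\[
\mathcal J(\lambda,h)=A(1)\Big(\varrho(q_e(\lambda))\sqrt{q_e(\lambda)^2-h}-j(q^+_\sigma(1))\Big).
\]
There is $\lambda_0>0$ such that $\mathcal J$ is smooth and $\p_\lambda\mathcal J\le-C^{-1}$ for $|\lambda|,|h|\le2\lambda_0$. Moreover $\mathcal J(0,0)=0$. By the same monotonicity, \eqref{exit} is equivalent, near the hydraulic state, to
\begin{equation}\label{exit2}
A(1)\big(\varrho(|\bu|)u_1-j(q_\sigma^+(1))\big)=\mathcal J(\lambda+s-\bar s,|\bu'|^2)\quad\text{on }z=1 .
\end{equation}

\subsection{The function spaces and the coordinate transformation}

Let $L=1/\e$ and $Q=(0,L)\times E$, with coordinates $(t,y)$. The $t$ component of a vector carries the index $0$, and its $y$ components carry a prime. For integers $0\le i\le i_*:=\lfloor L\rfloor$ put $Q_i=Q\cap\{|t-i|<1\}$. Every H\"older type norm on $Q$ means the maximum of the corresponding norms on the $Q_i$.

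Let $n$ be the distance to $\p E$ and $\vartheta$ the arc length on $\p E$. Fix $n_0<\frac13$ so that $(n,\vartheta)$ are coordinates for $n\le3n_0$. Fix a smooth $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,n_0]$ and to $0$ on $[2n_0,\infty)$. Set
\[
Z=\zeta(n)\p_\vartheta,\qquad\Pi f=f-\zeta(n)f|_{n=0}.
\]
For a vector field $v$ on $E$, let $\Pi v$ be obtained by applying $\Pi$ to the $\p_n$ component. Then $\Pi v$ is tangent to $\p E$, and $\Pi v=v$ if $v$ is tangent.

On $E$ let $r=\min(1,n)$. On $Q$ let $r$ be the minimum of $1$ and the distance to $\{0,L\}\times\p E$. For $O=E$ or $O=Q_i$ define
\[
\|f\|_{\X(O)}=\|f\|_{C^\beta(O)}+\|Zf\|_{C^\alpha(O)}+\sup_Or^{1-\beta}|\nabla f|+\sup_{x\ne\hat x\in O}\min(r(x),r(\hat x))^{\beta}\frac{|\nabla f(x)-\nabla f(\hat x)|}{|x-\hat x|^\alpha}.
\]
As $\beta=1+\alpha-\beta$, this is a standard weighted H\"older norm with one extra derivative along the edge. The space $\X$ contains $C^{1,\alpha}$ and is an algebra. For $\Phi\in C^2$ with $\Phi(0)=0$, and $f$ with values in a fixed compact set, $\|\Phi(f)\|_\X\le C(1+\|f\|_\X)\|f\|_\X$. Restriction to $t=0$ or $t=L$ is bounded into $\X(E)$. Functions in $\X(E)$ have boundary values in $C^{1,\alpha}(\p E)$. Hence $\Pi$ is bounded on $\X(E)$, as it is on $C^\alpha$, $C^1$ and $C^{1,\alpha}$.

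\begin{lemma}\label{spaces}
\begin{enumerate}[(1)]
\item If $f,g\in\X(E)$ and $f=0$ on $\p E$, then $\|f\nabla g\|_{C^\alpha(E)}\le C\|f\|_{\X(E)}\|g\|_{\X(E)}$.
\item Let $v,h\in\X(Q)$ and $f_0\in C^{1,\alpha}(\overline E)$. The problem $\p_tf+\Pi v\cdot\nabla_yf=h$, $f|_{t=0}=f_0$ has a unique solution, and
\[
\|f\|_{C^{1,\alpha}(Q_i)}\le C\exp\Big(C\sum_{l\le i}\|v\|_{\X(Q_l)}\Big)\Big(\|f_0\|_{C^{1,\alpha}(E)}+\sum_{l\le i}\|h\|_{\X(Q_l)}\Big).
\]
The same estimate holds with the norms of $f$, $f_0$ and $h$ replaced by $C^\alpha$ norms.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let both norms be $1$. Then $|f|\le Cr^\beta$ and $|f\nabla g|\le Cr^{2\beta-1}=Cr^\alpha$. This settles the pairs with $|y-\hat y|\ge r(y)/2$. For the other pairs, the increment of $f\nabla g$ is at most
\[
Cr^\beta r^{-\beta}|y-\hat y|^\alpha+C|y-\hat y|^\beta r^{\beta-1}\le C|y-\hat y|^\alpha .
\]

(2) Put $r_0(t)=\min(t,L-t,1)\le r$. For $|t-l|<1$,
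\[
\|\Pi v(t)\|_{C^1(E)}\le Cr_0^{\beta-1}\|v\|_{\X(Q_l)},\qquad\|\Pi v(t)\|_{C^{1,\alpha}(E)}\le Cr_0^{-\beta}\|v\|_{\X(Q_l)},
\]
and likewise for $h$. Both weights are integrable. So the characteristics are unique, and they preserve $E$ and $\p E$. By Gronwall's inequality, the flow between any two times less than $i+1$ is bounded in $C^{1,\alpha}(E)$ by the exponential factor in the statement. Integration along characteristics gives the stated bounds for $f(t,\cdot)$ in $C^{1,\alpha}(E)$ and in $C^\alpha(E)$.

Along a characteristic, $f$ has derivative $h$, and $\nabla_yf$ has derivative $\nabla_yh-(\nabla_y\Pi v)^T\nabla_yf=O(r_0^{\beta-1})$. Thus $f$ is Lipschitz and $\nabla_yf$ is $C^\beta$ along characteristics. This gives their H\"older continuity in $(t,y)$. Finally, $\p_tf$ is read off from the equation.
\end{proof}

Let $\int_E\xi=0$, and let $\|\nabla\xi\|_{\X(E)}$ be small. Let $F_t$ be the flow of $\zeta(n)\p_n$, and extend $\xi$ to $Q$ by $\eta(t,y)=\zeta(t)\xi(F_t(y))$. The distance from $F_t(y)$ to $\p E$ is at least $\min(n+t,n_0)$, and $Z$ commutes with $F_t$ where $n+t<n_0$. Therefore
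\begin{equation}\label{eta}
\|(\eta,\nabla\eta)\|_{\X(Q)}\le C\|\nabla\xi\|_{\X(E)},\qquad\|\eta\|_{C^{1,\alpha}(Q)}\le C\|\nabla\xi\|_{C^\alpha(E)},\qquad\eta=0\ \text{ for }t\ge1 .
\end{equation}
With $\ell=1-\sigma$, we map $Q$ onto $\Omega^+$ by
\[
X(t,y)=(z,\e\Psi_z(y)),\qquad z=\sigma+\e\ell t+\e\eta(t,y),
\]
and put $J=\e^{-1}\nabla X$. Functions on $\Omega^+$ are identified with functions on $Q$ through $X$. The distance in Theorem \ref{existence} is, for a solution with velocity $\bu$,
\begin{equation}\label{dist}
\mathbf d=\|\bu-q^-\mathbf e_1\|_{L^\infty(\Omega^-)}+\|\nabla\xi\|_{\X(E)}+\|\bu-q_\sigma^+\mathbf e_1\|_{\X(Q)} .
\end{equation}

We introduce
\[
\phi^a=\int_\sigma^zq_\sigma^++\e^2q_\sigma^+\chi,\qquad\mathbf m=j(q^+_\sigma)(1,\e\nabla_Y\chi).
\]
The field $\mathbf m$ is divergence free and tangent to the wall. Moreover $\nabla_x\phi^a=q^+_\sigma(1,\e\nabla_Y\chi)+O(\e^2)$, so that $\varrho(|\nabla_x\phi^a|)\nabla_x\phi^a-\mathbf m=O(\e^2)$. The new unknown $w$ and the associated quantities are defined by
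\begin{gather*}
\bu=\nabla_x\phi^a+J^{-T}w,\qquad G=(\det J)J^{-1}\big(\varrho(|\bu|)\bu-\mathbf m\big),\\
U=J^{-1}\bu,\qquad v=\frac{U'}{U^0},\qquad T=\frac{c^2}{\gamma U^0}.
\end{gather*}
By Piola's identity, the first equation in \eqref{crocco} becomes $\dv G=0$. The slip condition is equivalent to $G'\cdot\nu=0$, and also to $v\cdot\nu=0$, where $\nu$ is the normal to $\p E$.

Let $\mathbf a=(\e,\eta,\nabla\eta,w)$. We write $O_k$ for a homogeneous polynomial of degree $k$ in $\mathbf a$ whose coefficients are functions of $(\sigma,\e t,y,\mathbf a)$, bounded in $C^4$ independently of $\e$. Treat $\bar z=\sigma+\e\ell t$ as an independent variable. At $\mathbf a=0$ we have $J=\diag(\ell,\nabla\Psi_{\bar z})$. When $w=0$ we have $G=O(\e^2)$, whatever $\eta$ is. Hence Taylor's formula gives
\begin{equation}\label{taylor}
G=aw+\mathcal R,\qquad\mathcal R=O_2,\qquad v=O_1,\qquad T-\bar T=O_1,\qquad|\bu'|^2=O_2 .
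\end{equation}
Here, with all quantities evaluated at $z=\bar z$ and $q=q^+_\sigma(\bar z)$,
\[
a=\ell A\varrho\,\diag\big(\ell^{-2}(1-M^2),\ (\nabla\Psi^T\nabla\Psi)^{-1}\big),\qquad\bar T(t)=\frac{\ell c^2}{\gamma q}.
\]
The matrix $a$ is block diagonal and uniformly positive definite, and its derivatives are uniformly bounded.

We turn to the front. By \eqref{up}, $\e^{-1}(\phi^--\phi^a)=\text{const}+q_0\xi+\e\Gamma(\sigma,y,\xi)$ on $\mathcal S$, where $q_0=q^-(\sigma)-q^+_\sigma(\sigma)\ge C^{-1}$ and $\|\Gamma\|_{C^4}\le C$. The first condition in \eqref{rh2} thus reads
\begin{equation}\label{front}
w'(0,y)=\nabla_y\big(q_0\xi(y)+\e\Gamma(\sigma,y,\xi(y))\big).
\end{equation}
Let $b=\zeta(n)\,\bN\cdot\nabla_xn/|\nabla_xn|$, a function on $E$. It vanishes on $\p E$ exactly when the front is orthogonal to the wall. We define
\begin{equation}\label{s0}
s_0=\Sigma\Big(|\bu^-|,\ \frac{\bu^-\cdot\bN}{(|\bN|^2-b^2+(\Pi b)^2)^{1/2}}\Big),\qquad g_0=A(z)\big(e^{s_0}\varrho(|\bu^-|)\bu^--\mathbf m\big)\cdot\bN\quad\text{on }\mathcal S .
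\end{equation}
The first row of $(\det J)J^{-1}$ is $A\bN$ at $t=0$ and $A\mathbf e_1$ at $t=L$. So for an orthogonal front, the other two conditions in \eqref{rh2} say that $s=s_0$ and $G^0=g_0$ at $t=0$. The projection in \eqref{s0} makes the next lemma true for all fronts, including those met during the iteration.

\begin{lemma}[The entropy on the front]\label{entropy}
If $\Xi:=\e+\|\nabla\xi\|_{\X(E)}$ is small, then
\[
\|s_0-\bar s\|_{C^{1,\alpha}(E)}+\|g_0\|_{\X(E)}\le C\,\Xi^2 .
\]
\end{lemma}

\begin{proof}
The difference $s_0-\bar s$ is a smooth function of $\sigma$ and of the four quantities
\begin{equation}\label{four}
|\bu^-|-q^-(\sigma),\qquad\bu^-\cdot\bN-q^-(\sigma),\qquad|\bN|^2-b^2-1,\qquad(\Pi b)^2,
\end{equation}
and it vanishes when they do. The vectors $\e\nabla_xy_k$ are bounded and their first components are $O(\e)$. Together with \eqref{up}, this shows that the first three quantities are $O_2$ and that $b=O_1$. We claim that all four are $O(\Xi^2)$ in $C^{1,\alpha}(E)$.

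Only the collar $n\le n_0$ needs attention. There $\xi$ and $\p_\vartheta\xi$ are $O(\Xi)$ in $C^{1,\alpha}$, because $Z\nabla\xi\in C^\alpha$, and
\[
\bN=\mathbf e_1-\e\,\p_\vartheta\xi\,\nabla_x\vartheta-\e\,\p_n\xi\,\nabla_xn .
\]
The first quantity does not involve $\p_n\xi$. Neither does the third, since $|\bN|^2-b^2$ is the squared length of the part of $\bN$ orthogonal to $\nabla_xn$. In the second, $\p_n\xi$ appears only in the term $\e(\bu^-\cdot\nabla_xn)\p_n\xi$. The factor $\bu^-\cdot\nabla_xn$ is bounded in $C^{1,\alpha}(E)$ by \eqref{up} and vanishes on $\p E$, so Lemma \ref{spaces}(1) applies. For the fourth, apply Lemma \ref{spaces}(1) with $f=g=\Pi b$. This proves the bound for $s_0$.

By \eqref{hyd} and \eqref{up}, $e^{\bar s}\varrho(|\bu^-|)\bu^--\mathbf m=O(\e^2)$. Hence
\begin{equation}\label{g0}
g_0=O_2+(e^{s_0-\bar s}-1)O_0,
\end{equation}
which gives the bound for $g_0$.
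\end{proof}

\noindent{\bf Problem TS.} Given $\sigma\in I$, find $w\in\X(Q)$, a function $\xi$ of mean zero with $\nabla\xi\in\X(E)$, a number $|\lambda|\le\lambda_0$, and $s,\tau\in C^{1,\alpha}(\overline Q)$, such that $w-\tau\nabla s$ is a gradient, \eqref{front} holds, and
\begin{align}
&(\p_t+v\cdot\nabla_y)s=0,\qquad(\p_t+v\cdot\nabla_y)\tau=T,\qquad(s,\tau)|_{t=0}=(s_0,0),\label{ts1}\\
&\dv G=0,\quad G'\cdot\nu|_{\p E}=0,\quad G^0|_{t=0}=g_0,\quad G^0|_{t=L}=\mathcal J(\lambda+s-\bar s,|\bu'|^2).\label{ts2}
\end{align}

\begin{lemma}[Equivalence]\label{equiv}
Let $\e$, $\|w\|_{\X(Q)}$ and $\|\nabla\xi\|_{\X(E)}$ be small. Then $(w,\xi)$ comes from a transonic shock solution with upstream flow $\bu^-$ and exit pressure $e^\lambda\mathcal P_0(\sigma)$ if and only if it comes from a solution of Problem TS. In that case the front is orthogonal to the wall.
\end{lemma}

\begin{proof}
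In both problems $\bu$ is tangent to the wall, and $\bu-\bu^-$ is a nonzero multiple of $\bN$ on $\mathcal S$. So $\bN$ is tangent to the wall along the foot, which means $\Pi b=b$. Also $\Pi v=v$. By the proof of Lemma \ref{spaces}(2), the streamlines satisfy the hypothesis of Lemma \ref{clebsch}.

For a transonic shock solution, $s$ is constant on streamlines and equals $s_0$ on the front. It lies in $C^{1,\alpha}(\overline Q)$ by Lemmas \ref{entropy} and \ref{spaces}(2), and so does the solution $\tau$ of \eqref{ts1}. The exit state is close to the hydraulic one, so $|\lambda|\le\lambda_0$. Both implications now follow from \eqref{crocco}, \eqref{rh2}, \eqref{exit2} and Lemma \ref{clebsch}, applied with $\e\tau$ in place of $\tau$.
\end{proof}

\begin{theorem}\label{main}
There are $\e_0,\delta_1,C>0$ such that for $0<\e<\e_0$ and $\sigma\in I$, Problem TS has exactly one solution with $\|w\|_{\X(Q)}+\|\nabla\xi\|_{\X(E)}\le\delta_1$. It satisfies
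\begin{equation}\label{m1}
\|w\|_{\X(Q)}+\|s-\bar s\|_{C^{1,\alpha}(Q)}+|\lambda|+\e\|\nabla\xi\|_{\X(E)}\le C\e^2 .
\end{equation}
The solutions for $\sigma,\hat\sigma\in I$ satisfy
\begin{equation}\label{m2}
|\lambda-\hat\lambda|+\e\|\xi-\hat\xi\|_{C^{1,\alpha}(E)}\le C\e^2|\sigma-\hat\sigma| .
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{existence}]
Put $\mathcal P_\e(\sigma)=e^{\lambda(\sigma)}\mathcal P_0(\sigma)$. By \eqref{m1} and \eqref{m2}, $\mathcal P_\e-\mathcal P_0$ is $O(\e^2)$ in the Lipschitz norm on $I$. Since $\mathcal P_0'<0$, for small $\e$ the function $\mathcal P_\e$ is decreasing and uniformly bi-Lipschitz, and its range contains $\mathcal I$. So each $P_e\in\mathcal I$ equals $\mathcal P_\e(\sigma)$ for exactly one $\sigma\in I$, and $|\sigma-\bar\sigma|\le C\e^2$.

Lemma \ref{equiv} gives a transonic shock solution. Statements (1) and (2) follow from \eqref{m1} and $\curl\bu=\e\nabla_x\tau\times\nabla_xs$. Statement (3) follows from \eqref{m2}, because $f=\sigma+\e\xi$.

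Finally, consider a solution with $\sigma\in I$ and $\mathbf d\le\delta_0$. Its upstream flow is $\bu^-$ by Lemma \ref{upstream}, and $\|w\|_{\X(Q)}\le C(\delta_0+\e)$. For small $\delta_0$ and $\e$ it is therefore the solution given by Theorem \ref{main} for its own $\sigma$. Then $\mathcal P_\e(\sigma)=P_e$, which determines $\sigma$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Given $w\in\X(Q)$ and $\xi$ of mean zero, set
\[
\Xi=\e+\|\nabla\xi\|_{\X(E)},\qquad W_i=\|w\|_{\X(Q_i)},\qquad S_i=\sum_{l\le i}(\e+W_l).
\]
We assume that
\begin{equation}\label{small}
\Xi\le\delta,\qquad W_i\le\delta\quad(0\le i\le i_*),
\end{equation}
where $\delta$ is small and independent of $\e$. In particular $|S_i-S_l|\le2\delta|i-l|$. We shall define a map $\mathcal T_\sigma:(w,\xi)\mapsto(w^*,\xi^*)$ on this whole set. Below, $\bu$, $v$, $T$, $\mathcal R$, $s_0$ and $g_0$ are computed from $(w,\xi)$.

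\medskip
{\bf Step 1.} We solve the transport problems
\begin{equation}\label{tr}
(\p_t+\Pi v\cdot\nabla_y)\tilde s=0,\qquad(\p_t+\Pi v\cdot\nabla_y)\tilde\tau=T-\bar T,\qquad(\tilde s,\tilde\tau)|_{t=0}=(s_0-\bar s,0),
\end{equation}
and put $s=\bar s+\tilde s$ and $\tau=\bar\tau+\tilde\tau$, where $\bar\tau(t)=\int_0^t\bar T$. By \eqref{eta} and \eqref{taylor},
\[
\sum_{l\le i}\big(\|v\|_{\X(Q_l)}+\|T-\bar T\|_{\X(Q_l)}\big)\le C(S_i+\Xi).
\]
Lemmas \ref{spaces} and \ref{entropy} give
\begin{equation}\label{tr2}
\sup_Q|\tilde s|\le C\,\Xi^2,\qquad\|\tilde s\|_{C^{1,\alpha}(Q_i)}\le C\,\Xi^2e^{CS_i},\qquad\|\tilde\tau\|_{C^{1,\alpha}(Q_i)}\le Ce^{CS_i}.
\end{equation}

\medskip
{\bf Step 2.} The field $\tau\nabla s$ is only $C^\alpha$, and $\bar\tau$ grows linearly. We remove both defects by adding a gradient. Extend functions from $Q$ to $\mathbb R^3$ by higher order reflections in $t$ and $n$, followed by a cutoff. This linear extension is bounded in $C^\alpha$ and in $C^{1,\alpha}$, locally in $t$ and uniformly in $L$.

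Let $\mathcal N(x)=\zeta(|x|)/(4\pi|x|)$. Then $-\Delta(\mathcal N*V)=V-\mathcal N_0*V$ for some $\mathcal N_0\in C_c^\infty$. For extended functions $f$ and $g$, with $V=f\nabla g$, define
\[
\mathcal K(f,g)=\mathcal N_0*V+\curl\big(\mathcal N*(\nabla f\times\nabla g)\big)=V+\nabla\dv(\mathcal N*V).
\]
Convolution with $\mathcal N$ maps $C^\alpha$ to $C^{2,\alpha}$. The two expressions for $\mathcal K$ and the identity $\mathcal K(f,g)+\mathcal K(g,f)=(\nabla\mathcal N_0)*(fg)$ yield
\begin{equation}\label{bil}
\begin{split}
\|\mathcal K(f,g)\|_{C^{1,\alpha}}&\le C\|f\|_{C^{1,\alpha}}\|g\|_{C^{1,\alpha}},\\
\|\mathcal K(f,g)\|_{C^\alpha}&\le C\min\big(\|f\|_{C^\alpha}\|g\|_{C^{1,\alpha}},\ \|f\|_{C^{1,\alpha}}\|g\|_{C^\alpha}\big).
\end{split}
\end{equation}
The norms on the left are taken on $Q_i$, and those on the right on the $Q_l$ with $|l-i|\le C$. Now set
\[
K=\mathcal K(\tilde\tau,\tilde s)-\tilde s\nabla\bar\tau .
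\]
Since $-\tilde s\nabla\bar\tau=\bar\tau\nabla\tilde s-\nabla(\bar\tau\tilde s)$, the difference $K-\tau\nabla s$ is the gradient of a $C^1(\overline Q)$ function. By \eqref{tr2} and \eqref{bil},
\begin{equation}\label{K}
\|K\|_{C^{1,\alpha}(Q_i)}\le C\,\Xi^2e^{CS_i}.
\end{equation}

\medskip
{\bf Step 3.} We determine the exit pressure from the balance of mass. Put
\[
g_1=\mathcal J(\lambda+\tilde s,|\bu'|^2)\big|_{t=L}.
\]
The functions $\tilde s$, $|\bu'|^2$ and $g_0$ are uniformly small, and $\p_\lambda\mathcal J\le-C^{-1}$. So exactly one $|\lambda|\le\lambda_0$ satisfies $\int_Eg_1=\int_Eg_0$. For this $\lambda$,
\begin{equation}\label{g1}
|\lambda|\le C(\Xi^2+W_{i_*}^2),\qquad\|g_1\|_{\X(E)}\le C\big(\Xi^2e^{CS_{i_*}}+W_{i_*}^2\big).
\end{equation}

\medskip
{\bf Step 4.} With $H=aK+\mathcal R$, we solve
\begin{equation}\label{lin}
\begin{cases}
\dv(a\nabla\psi+H)=0&\text{in }Q,\\
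(a\nabla\psi+H)'\cdot\nu=0&\text{on }(0,L)\times\p E,\\
(a\nabla\psi+H)^0=g_0\ \text{ on }t=0,\quad&(a\nabla\psi+H)^0=g_1\ \text{ on }t=L.
\end{cases}
\end{equation}
The next lemma requires no compatibility condition at the edges.

\begin{lemma}\label{linear}
There are $\kappa,C>0$, independent of $L$, with the following property. For any $H\in\X(Q)$ and $g_0,g_1\in\X(E)$ with $\int_Eg_0=\int_Eg_1$, the problem \eqref{lin} has a weak solution, unique up to a constant, and
\[
\|\nabla\psi\|_{\X(Q_i)}\le C\Big(\max_le^{-\kappa|i-l|}\|H\|_{\X(Q_l)}+\|g_0\|_{\X(E)}+e^{-\kappa(i_*-i)}\|g_1\|_{\X(E)}\Big).
\]
The same holds with $\X$ replaced by $C^\alpha$ throughout.
\end{lemma}

\begin{proof}
The weak formulation is
\[
\int_Q(a\nabla\psi+H)\cdot\nabla\varphi=\int_E\big(g_1\varphi(L,\cdot)-g_0\varphi(0,\cdot)\big),\qquad\varphi\in H^1(Q),
\]
and the Lax--Milgram theorem gives existence and uniqueness. Write $\psi=\bar\psi(t)+\tilde\psi$, where $\bar\psi$ is the mean over $E$. Take
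\[
\varphi=\omega\tilde\psi+\int_0^t\omega\,\p_t\bar\psi\,dt,\qquad\omega=e^{-3\kappa|t-i|}.
\]
Then $\nabla\varphi=\omega\nabla\psi+\tilde\psi\nabla\omega$. By Poincar\'e's inequality on $E$, the second term can be absorbed if $\kappa$ is small. The right side of the weak formulation equals
\[
\omega(L)\int_Eg_1\tilde\psi(L,\cdot)-\omega(0)\int_Eg_0\tilde\psi(0,\cdot)+\Big(\int_Eg_0\Big)\int_0^L\omega\,\p_t\bar\psi\,dt .
\]
The trace inequality on $Q_0$ and $Q_{i_*}$ and the bound $\int\omega\,dt\le C$ now give
\[
\int_Q\omega|\nabla\psi|^2\le C\Big(\int_Q\omega|H|^2+\|g_0\|_{L^2}^2+\omega(L)\|g_1\|_{L^2}^2\Big).
\]
This is the asserted estimate with a local $L^2$ norm on the left.

It remains to bound $\nabla\psi$ on $Q_i$ by $\|\psi\|_{L^2}$ and the data on a slightly longer slab, after subtracting a constant from $\psi$. Away from $t=0$ and $t=L$, this follows from the $C^{1,\alpha}$ and $C^{2,\alpha}$ estimates for the conormal problem on a smooth boundary \cite{gt,lieb}. The two ends are alike, so we consider $t=0$ and normalize these local quantities to be at most $1$.

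\emph{H\"older estimates.} Let $\alpha'\in\{\alpha,\beta\}$ and $H,g_0\in C^{\alpha'}$. Choose $\psi_0\in C^{1,\alpha'}$ with $a^{00}\p_t\psi_0=g_0-H^0$ at $t=0$. For example, extend $(g_0-H^0)/a^{00}$ from $\{0\}\times E$ to $\mathbb R^2$, mollify it at scale $t$, and multiply by $t$. Then $\psi-\psi_0$ solves \eqref{lin} near $t=0$ with zero boundary data and with $H$ replaced by
\[
\hat H=H+a\nabla\psi_0-(g_0,0,0)\in C^{\alpha'},\qquad\hat H^0|_{t=0}=0 .
\]
Reflect $\psi-\psi_0$, $a$ and $\hat H'$ evenly across $t=0$, and $\hat H^0$ oddly. Since $a$ is block diagonal, the result is a conormal problem in a smooth cylinder, with Lipschitz coefficients and $C^{\alpha'}$ data. Hence $\|\nabla\psi\|_{C^{\alpha'}}\le C$ locally. This proves the $C^\alpha$ version of the lemma and the $C^\beta$ part of the $\X$ version.

\emph{Weighted estimates.} Let $x_0$ be at a small distance $r$ from the edge, and let $\psi_1$ be $\psi$ minus its first order Taylor polynomial at $x_0$. The ball of radius $r/4$ about $x_0$ meets at most one face. In this ball $|\nabla\psi_1|\le Cr^\beta$, so the conormal derivative of $\psi_1$ is $O(r^\beta)$. By \eqref{lin}, both $\dv(a\nabla\psi_1)$ and the tangential gradient of that conormal derivative are $O(r^{\beta-1})$, with $C^\alpha$ seminorms $O(r^{\beta-1-\alpha})$. The rescaled Schauder estimate gives $|\nabla^2\psi|\le Cr^{\beta-1}$ and $[\nabla^2\psi]_\alpha\le Cr^{-\beta}$ in the ball of radius $r/8$. These imply the two weighted bounds.

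\emph{The derivative along the edge.} The flow of $Z$ preserves $Q$ and its faces. The composition $\psi_h$ of $\psi$ with the time $h$ map solves \eqref{lin} with transformed data $a_h$, $H_h$, $g_{0,h}$. So $(\psi_h-\psi)/h$ solves \eqref{lin} near $t=0$ with the data
\[
h^{-1}\big(H_h-H+(a_h-a)\nabla\psi_h\big),\qquad h^{-1}(g_{0,h}-g_0).
\]
These are bounded in $C^\alpha$ as $h\to0$, because $ZH$, $Zg_0$ and $\nabla\psi$ are $C^\alpha$. The H\"older estimate gives $\|\nabla Z\psi\|_{C^\alpha}\le C$, and hence $\|Z\nabla\psi\|_{C^\alpha}\le C$.
\end{proof}

\medskip
{\bf Step 5.} We define the new velocity and the new front. Put $w^*=\nabla\psi+K$. Then $w^*-\tau\nabla s$ is a gradient. As $\tau=0$ at $t=0$, the field $(w^*)'(0,\cdot)$ is a gradient on $E$. So there is a unique $\xi^*$ of mean zero with
\begin{equation}\label{newfront}
q_0\nabla\xi^*=(w^*)'(0,\cdot)-\e\nabla_y\big(\Gamma(\sigma,y,\xi(y))\big).
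\end{equation}
This defines $\mathcal T_\sigma$.

Under \eqref{small}, the fixed points of $\mathcal T_\sigma$ are exactly the solutions of Problem TS. Indeed, at a fixed point $G=a\nabla\psi+H$, so \eqref{ts2} holds. Then $\Pi v=v$, and \eqref{tr} and \eqref{newfront} become \eqref{ts1} and \eqref{front}. Conversely, a solution of Problem TS has $\Pi v=v$, so its $s$ and $\tau$ are those of Step 1. Its $\lambda$ is that of Step 3, by the divergence theorem. Finally, $w-K$ is the gradient of a solution of \eqref{lin}. Thus $w^*=w$ and $\xi^*=\xi$.

By \eqref{taylor} and \eqref{K}, $\|H\|_{\X(Q_l)}\le C(\Xi^2e^{C_1S_l}+W_l^2)$, where we take $C_1$ to exceed the exponent in \eqref{g1} as well. Decrease $\delta$ so that $2C_1\delta\le\kappa$. Then
\begin{equation}\label{slow}
e^{-\kappa|i-l|}e^{C_1S_l}\le e^{C_1S_i}.
\end{equation}
Lemmas \ref{linear} and \ref{entropy}, together with \eqref{g1} and \eqref{newfront}, give the basic estimates
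\begin{align}
\|w^*\|_{\X(Q_i)}&\le C\,\Xi^2e^{C_1S_i}+C\max_le^{-\kappa|i-l|}W_l^2,\label{key1}\\
\|\nabla\xi^*\|_{\X(E)}&\le C_2\big(\e+\|w^*\|_{\X(Q_0)}\big).\label{key2}
\end{align}
Let
\[
\mathcal B=\Big\{(w,\xi):\ \|w\|_{\X(Q)}\le\e,\quad\|\nabla\xi\|_{\X(E)}\le2C_2\e,\quad\int_E\xi=0\Big\}.
\]
On $\mathcal B$ we have $\Xi\le C\e$ and $S_i\le2\e(L+1)\le4$. Hence
\begin{equation}\label{onB}
\|(w^*,\nabla\psi,K)\|_{\X(Q)}+\|\tilde s\|_{C^{1,\alpha}(Q)}+|\lambda|\le C\e^2,\qquad\|\tilde\tau\|_{C^{1,\alpha}(Q)}\le C .
\end{equation}
By \eqref{key2}, $\mathcal T_\sigma$ maps $\mathcal B$ into itself for small $\e$.

\medskip
{\bf Step 6.} We prove the contraction and the dependence on $\sigma$ together. Take $(w,\xi),(\hat w,\hat\xi)\in\mathcal B$ and $\sigma,\hat\sigma\in I$. Quantities computed from the second triple carry a hat, and $\mathfrak d f=f-\hat f$. Put
\[
\Lambda=\|\mathfrak dw\|_{C^\alpha(Q)}+\|\nabla\mathfrak d\xi\|_{C^\alpha(E)}+\e|\mathfrak d\sigma| .
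\]
On $\mathcal B$ we have $\|\mathbf a\|_{C^\alpha}\le C\e$, so $\|\mathfrak dO_k\|_{C^\alpha}\le C\e^{k-1}\Lambda$. By \eqref{taylor}, \eqref{four} and \eqref{g0},
\[
\|\mathfrak dv\|_{C^\alpha}+\|\mathfrak d(T-\bar T)\|_{C^\alpha}\le C\Lambda,\qquad\|\mathfrak d\mathcal R\|_{C^\alpha}+\|\mathfrak d(s_0-\bar s)\|_{C^\alpha}+\|\mathfrak dg_0\|_{C^\alpha}\le C\e\Lambda .
\]
The differences of the transported quantities satisfy
\begin{align*}
(\p_t+\Pi\hat v\cdot\nabla_y)\mathfrak d\tilde s&=-\Pi\mathfrak dv\cdot\nabla_y\tilde s,\\
(\p_t+\Pi\hat v\cdot\nabla_y)\mathfrak d\tilde\tau&=\mathfrak d(T-\bar T)-\Pi\mathfrak dv\cdot\nabla_y\tilde\tau .
\end{align*}
By Lemma \ref{spaces}(2) and \eqref{onB},
\[
\|\mathfrak d\tilde s\|_{C^\alpha(Q)}\le C(\e\Lambda+L\e^2\Lambda)\le C\e\Lambda,\qquad\|\mathfrak d\tilde\tau\|_{C^\alpha(Q)}\le CL\Lambda .
\]
The factor $L$ in the second bound is harmless, because $\tilde\tau$ enters $K$ only in a product with $\tilde s$. Indeed, \eqref{bil} gives
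\[
\|\mathfrak dK\|_{C^\alpha(Q)}\le C\big(\e^2\|\mathfrak d\tilde\tau\|_{C^\alpha}+\|\mathfrak d\tilde s\|_{C^\alpha}+\e^2|\mathfrak d\sigma|\big)\le C\e\Lambda .
\]
Subtracting the two mass balances of Step 3 gives $|\mathfrak d\lambda|+\|\mathfrak dg_1\|_{C^\alpha}\le C\e\Lambda$. The function $\mathfrak d\psi$ solves \eqref{lin} with the data $\mathfrak dH+(\mathfrak da)\nabla\hat\psi$, $\mathfrak dg_0$ and $\mathfrak dg_1$. The $C^\alpha$ version of Lemma \ref{linear} and \eqref{newfront} now yield
\begin{equation}\label{contr}
\|\mathfrak dw^*\|_{C^\alpha(Q)}+|\mathfrak d\lambda|\le C\e\Lambda,\qquad\|\nabla\mathfrak d\xi^*\|_{C^\alpha(E)}\le C\e\Lambda+C\e|\mathfrak d\sigma| .
\end{equation}

Take first $\sigma=\hat\sigma$. For small $\e$, \eqref{contr} shows that $\mathcal T_\sigma$ contracts in the norm $\|w\|_{C^\alpha}+\|\nabla\xi\|_{C^\alpha}$. The set $\mathcal B$ is complete in this norm, since the $\X$ norm is lower semicontinuous under uniform convergence. So $\mathcal T_\sigma$ has exactly one fixed point in $\mathcal B$, and \eqref{m1} follows from \eqref{onB}. For the fixed points with parameters $\sigma$ and $\hat\sigma$, \eqref{contr} gives first $\Lambda\le C\e|\mathfrak d\sigma|$ and then \eqref{m2}.

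\medskip
{\bf Step 7.} It remains to show that every fixed point satisfying \eqref{small} belongs to $\mathcal B$. Let $W=\max_iW_ie^{-C_1S_i}$. By \eqref{slow},
\[
e^{-\kappa|i-l|}W_l^2\le\delta We^{C_1S_i}.
\]
So \eqref{key1} gives $W\le C\,\Xi^2+C\delta W$. For small $\delta$ it follows that
\[
W_i\le C\,\Xi^2e^{C_1S_i}\qquad(0\le i\le i_*).
\]
Since $S_0\le2\delta$, the case $i=0$ and \eqref{key2} give $\Xi\le C\e+C\,\Xi^2$. Hence $\Xi\le C\e$ if $\delta$ is small. Now argue by induction on $i$. If $W_l\le\e$ for all $l<i$, then $S_i\le2\e L+2\delta\le4$, and so $W_i\le Ce^{4C_1}\e^2\le\e$ for small $\e$. Thus $\|w\|_{\X(Q)}\le\e$, and $(w,\xi)\in\mathcal B$ by \eqref{key2}. Taking $\delta_1=\delta/2$ and $\e_0\le\delta/2$ completes the proof of Theorem \ref{main}.\qed

\section{Appendix: The flow ahead of the shock}

We prove Lemma \ref{upstream}. The linearized potential equation is of Keldysh type. We use the multiplier method for accelerating flows of Kuz'min \cite{kuz02}; see also \cite{bdx25,wx24}. An additional multiplier, which acts on the part of the potential with zero mean over the section, handles the deformation of the sections.

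In this appendix the letters $a,b,e,f,g,w,H,\psi$ are used independently of Sections \ref{reformulation} and \ref{proof}. We work on $(-1,1)\times E$, write $D=(\p_z,D')=(\p_z,\e^{-1}\nabla_y)$, and denote the $L^2$ norm by $\|\cdot\|$. The $z$ component of a vector carries the index $0$. For a function $w$, we let $\tilde w$ be $w$ minus its mean over $E$. Thus $\|\tilde w\|\le C\e\|Dw\|$.

\medskip
{\bf Step 1.} We reduce the existence to a linear estimate. We have $\nabla_x=J_0^{-T}D$, where
\[
J_0=\begin{pmatrix}1&0\\\e\nabla_Y\chi&\nabla\Psi_z\end{pmatrix}.
\]
With $F(z,y,p)=-A\,\mathsf p(|J_0^{-T}p|)$, the potential equation is $D\cdot F_p(D\phi)=0$. We impose the slip condition, and $\phi=0$ at $z=-1$. Set
\[
\phi^b=\int_{-1}^zq^-+\e^2q^-\chi+\e^4n\zeta(n)h_\e(z,\vartheta).
\]
On the wall, the first two terms contribute $O(\e^2)$ to $\nabla_x\phi^b\cdot\nabla_xn$. The third contributes $\e^4h_\e|\nabla_xn|^2$, and $|\nabla_xn|\sim\e^{-1}$. So there is $h_\e$, bounded with all its derivatives, for which $\phi^b$ satisfies the slip condition exactly. The mass flux of $\phi^b$ differs from the divergence free field $j(q^-)(1,\e\nabla_Y\chi)$ by $O(\e^2)$ in the axial component and by $O(\e^3)$ in the others. Hence, in every $C^m$ norm,
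\[
D\cdot F_p(D\phi^b)=O(\e^2),\qquad a^b:=F_{pp}(D\phi^b)=\diag(k_0,k_1)+O(\e),
\]
where $k_0(z)=Aj'(q^-)$ and $k_1=A\varrho(q^-)(\nabla\Psi^T\nabla\Psi)^{-1}>0$. We have $zk_0<0$ for $z\ne0$, and $k_0'(0)<0$. Near the inlet, $\phi^b$ is an exact uniform flow.

Put $\phi=\phi^b+\psi$, and multiply the potential equation by $\varrho^b/\varrho$, where the index $b$ refers to $\phi^b$. This gives
\begin{equation}\label{A1}
D\cdot(a^bD\psi)+e:D^2\psi=f,\qquad\nu\cdot(a^bD\psi)'=0\ \text{ on the wall},\qquad\psi|_{z=-1}=0 .
\end{equation}
Here $e$ and $f$ are smooth functions of $(z,y,D\psi)$, with
\[
e=-A\varrho^bJ_0^{-1}\Big(\frac{\bu\otimes\bu}{c^2}-\frac{\bu^b\otimes\bu^b}{(c^b)^2}\Big)J_0^{-T}=O(|D\psi|),\qquad f=O(\e^2+\e^{-1}|D\psi|^2).
\]
Let $\mathcal V$ be the set of $\psi$ that satisfy the wall condition in \eqref{A1}, have an odd extension across $z=-1$ of class $H^{11}$, and obey $\|D\psi\|_{H^{10}}\le\e^{3/2}$. If $e$ and $f$ are evaluated at an element of $\mathcal V$, then
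\begin{equation}\label{A2}
\|e\|_{H^{10}}\le C\e^{3/2},\qquad e=e^T,\qquad e\,(0,\nu)^T=0\ \text{ on the wall},
\end{equation}
and $\|f\|_{H^{10}}\le C\e^2$. Moreover, $f$ and the mixed $(z,y)$ entries of $e$ have odd $H^{10}$ extensions across the inlet, and the other entries of $e$ have even ones. We claim that for any $e$ satisfying \eqref{A2} and any $f\in H^{10}$ with these parities, the linear problem \eqref{A1} has a unique solution with an odd $H^{11}$ extension, and
\begin{equation}\label{A3}
\|D\psi\|_{H^{10}}\le C\|f\|_{H^{10}}.
\end{equation}

Granting this, the solution operator maps $\mathcal V$ into itself for small $\e$. The set $\mathcal V$ is convex and compact in $H^{10}$, and the operator is continuous in that topology by uniqueness. Schauder's theorem gives a fixed point. It satisfies $\|D\psi\|_{H^{10}}\le C\e^2$, which implies \eqref{up}.

\medskip
{\bf Step 2.} We construct the multiplier $\mathcal Mw=d(z)w_z+\mu(z)\tilde w$, where $d=(1-z^2)\exp\int_0^z\varpi$. We want $\mu\ge0$ to be supported in $z\le0$, and the matrices
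\[
\Q_l=\diag\Big(\tfrac12d'k_0-(l+\tfrac12)dk_0',\ \ (\mu-\tfrac12d')k_1-(l+\tfrac12)d\,\p_zk_1\Big),\qquad0\le l\le11,
\]
to be positive definite on $[-1,1]\times\overline E$. Up to the factor $\frac12\exp\int_0^z\varpi$, and apart from the term $\mu k_1$, the two blocks are
\[
-2zk_0+(1-z^2)\big(\varpi k_0-(2l+1)k_0'\big),\qquad2zk_1-(1-z^2)\big(\varpi k_1+(2l+1)\p_zk_1\big).
\]
Choose $\varpi_0>0$ so large that $\varpi_0k_1-(2l+1)\p_zk_1\ge k_1$ everywhere and $-\varpi_0k_0-(2l+1)k_0'>0$ on $[0,1]$. This is possible because $k_0'(0)<0$. The last inequality persists on $[-2z_0,1]$ for some $z_0\in(0,\frac14)$. Take a smooth $\varpi\ge-\varpi_0$ that equals $-\varpi_0$ on $[-z_0,1]$ and a large positive constant on $[-1,-2z_0]$. Then the first block is positive everywhere, and the second is positive for $z\ge-z_0$. Finally take $\mu$ large on $[-1,-z_0]$. These choices do not depend on $\e$.

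Put $a=a^b+e$. The operator in \eqref{A1} equals $D\cdot(aD\psi)-(D\cdot e)\cdot D\psi$, and $|D\cdot e|\le C\e^{1/2}$. Suppose that $w\in H^1$ solves $D\cdot(aDw+H)=g$ weakly, with zero conormal flux on the wall, and that $H,H_z,g\in L^2$. Assume one of the following:
\begin{enumerate}[(i)]
\item $w\in H^2$, and on the inlet either $w=0$ or $(aDw+H)^0=0$;
\item $w$, $H$ and $g$ vanish near the inlet.
\end{enumerate}
Then
\begin{equation}\label{A4}
\int\Q_0Dw\cdot Dw-\int d\,H_z\cdot Dw\le C\big(\|H\|+\|g\|+\e\|Dw\|\big)\|Dw\| .
\end{equation}
To prove this in case (i), test with $\mathcal Mw$. There are no boundary terms, because $d(\pm1)=\mu(1)=0$. We have
\begin{align*}
\int aDw\cdot D(dw_z)&=\int d'w_z(aDw)^0-\tfrac12(da)_zDw\cdot Dw,\\
\int aDw\cdot D(\mu\tilde w)&=\int\mu\big(k_0\tilde w_z^2+k_1D'w\cdot D'w\big)+O(\e)\|Dw\|^2,\\
\int H\cdot D\mathcal Mw&=-\int d\,H_z\cdot Dw+O(\|H\|\,\|Dw\|).
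\end{align*}
Since $\mu k_0\ge0$ and $\|\mathcal Mw\|\le C\|Dw\|$, the sum gives \eqref{A4}. In case (ii), first mollify in $z$ with a kernel supported in $z>0$, so that $\mathcal Mw$ is an admissible test function. By Friedrichs' lemma, the commutator of the mollifier with $a$, applied to $Dw$, tends to zero in $L^2$ together with its $z$ derivative. So \eqref{A4} survives in the limit.

Taking $H=0$ in case (i) shows that the linear problem \eqref{A1} has at most one $H^2$ solution.

\medskip
{\bf Step 3.} We solve the linear problem in $H^{12}$ when the extensions of $e$ and $f$ are smooth. Let $V$ be the space of $H^1$ functions that vanish on the inlet, with norm $\|D\psi\|$. Let $\Phi$ be the subspace of smooth functions that vanish near the inlet. On $V\times\Phi$ put
\[
\mathcal A(\psi,\varphi)=\int aD\psi\cdot D\mathcal M\varphi+\big((D\cdot e)\cdot D\psi\big)\mathcal M\varphi .
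\]
This form is continuous in $\psi$ for each $\varphi$, and $\mathcal A(\varphi,\varphi)\ge C^{-1}\|D\varphi\|^2$ by Step 2. Under these two hypotheses, Lions' lemma \cite[Chapter III]{lions} represents every functional on $\Phi$ that is bounded in the norm of $V$ as $\mathcal A(\psi,\cdot)$ for some $\psi\in V$. We apply it to $\varphi\mapsto-\int f\mathcal M\varphi$.

Every function in $C_c^\infty((-1,1)\times\overline E)$ equals $\mathcal M\varphi$ for some $\varphi\in\Phi$. To see this, integrate from the left the ordinary differential equations for the mean of $\varphi$ and for $\tilde\varphi$; the solution is independent of $z$ near $z=1$. So $\psi$ is a weak solution of \eqref{A1}. Near the inlet the equation is elliptic, and $\psi$ is smooth by odd reflection.

Let $\psi_1$ be the product of $\psi$ and a cutoff in $z$ that vanishes near the inlet and varies only where $\psi$ is smooth. It solves the same problem with additional smooth data. We show by induction that $D\p_z^l\psi_1\in L^2$ for $l\le11$.

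Let $R=(1+h\p_z)^{-1}$, $h>0$, with zero initial value at $z=-1$. Writing $V_0=(1+h\p_z)RV_0$, one checks that $\|R\|\le1$, that $R$ and $1-R$ have nonnegative quadratic forms on $L^2$, and that for Lipschitz $b$,
\[
R(bV_0)=bRV_0-hR(b_zRV_0),\qquad R\p_z(bV_0)=bR\p_zV_0+R(b_zRV_0).
\]
Assume the claim up to order $l-1$, and put $w=R\p_z^l\psi_1=h^{-1}(1-R)\p_z^{l-1}\psi_1\in H^1$. Applying $R\p_z^l$ to the equation puts us in case (ii), with
\[
H=O(1),\qquad H_z=(R+l-1)(a_zDw)+O(1),\qquad g=(D\cdot e)\cdot Dw+O(1).
\]
Here $O(1)$ means bounded in $L^2$ as $h\to0$. The left side of \eqref{A4} then equals
\[
\int\big((1-R)(\Q_{l-1}Dw)+R(\Q_lDw)\big)\cdot Dw+O(\e+h)\|Dw\|^2 .
\]
Fix $c_0>0$ with $\Q_m\ge2c_0$ for all $m$, and commute $R$ with $(\Q_m-c_0)^{1/2}$. This shows that the last expression is at least $(c_0-C\e-Ch)\|Dw\|^2$. So $\|Dw\|$ stays bounded as $h\to0$, which completes the induction. Elliptic regularity on the sections then gives $\psi\in H^{12}$.

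\medskip
{\bf Step 4.} We prove \eqref{A3} for these solutions. For $0\le l\le10$, the function $w=\p_z^l\psi$ solves $D\cdot(aDw+H)=g$ with
\[
H=[\p_z^l,a^b]D\psi,\qquad g=\p_z^lf-[\p_z^l,e]:D^2\psi+(D\cdot e)\cdot Dw .
\]
The conormal flux vanishes on the wall by \eqref{A2}, and (i) holds by parity. The product estimate in $H^{10}$ gives $\|g\|\le\|f\|_{H^{10}}+C\e^{1/2}\|D\psi\|_{H^{10}}$. Both $H$ and $H_z-l\,a_z^bDw$ are bounded by $C\sum_{m<l}|D\p_z^m\psi|$. So \eqref{A4}, the positivity of $\Q_l$ and induction on $l$ give
\begin{equation}\label{A5}
\sum_{l\le10}\|\p_z^lD\psi\|\le C\|f\|_{H^{10}}+C\e^{1/2}\|D\psi\|_{H^{10}}.
\end{equation}

Next write $(a^bD\psi)'=k_1D'\psi+\e\mathcal ED\psi$, where the matrix $\mathcal E$ is bounded with all its derivatives. On each section, $D'\psi$ is a gradient and
\[
\dv_y\big(k_1D'\psi+\e\mathcal ED\psi\big)=\e\big(f-e:D^2\psi-\p_z(a^bD\psi)^0\big),
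\]
with zero conormal flux. Elliptic estimates on $E$, applied to this problem and its $z$ derivatives, give
\begin{equation}\label{A6}
\sum_{l\le9}\|\p_z^lD'\psi\|_{L^2_zH_y^{10-l}}\le C\e\big(\|f\|_{H^{10}}+\|D\psi\|_{H^{10}}\big).
\end{equation}
The only terms of $\|D\psi\|_{H^{10}}$ not covered by \eqref{A5} and \eqref{A6} are the derivatives of order at most $9$ of $\nabla_y\psi_z=\e\p_zD'\psi$. They are bounded by $C\e\|D\psi\|_{H^{10}}$. This proves \eqref{A3} for small $\e$. The claim of Step 1 follows by approximating $e$ and $f$ in $H^{10}$ by smooth functions with the same parities and with \eqref{A2}.

\medskip
{\bf Step 5.} We prove uniqueness in $\Omega^-$. For a solution as in the lemma, $u_1>0$ and $\bu\cdot\bN>0$, so all streamlines come from the inlet. Hence $B$ and $s$ are constant, and $\curl\bu\times\bu=0$. The proof of Lemma \ref{clebsch}, with the inlet in place of $\mathcal S$, gives $\bu=\nabla_x\phi$ with $\phi\in C^2(\overline{\Omega^-})$ and $\phi=0$ on the inlet. Let $\psi=\phi-\phi^-$, so that $|D\psi|\le C\delta$. Put
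\begin{align*}
\mathcal L(z,y,p)&=F(D\phi^-+p)-F(D\phi^-)-F_p(D\phi^-)\cdot p\\
&=\tfrac12\big(k_0p_0^2+k_1p'\cdot p'\big)+O\big((\e+|p|)|p|^2\big).
\end{align*}
By \eqref{up}, this expansion may be differentiated once in $z$ or in $p$. We have $D\cdot\mathcal L_p(D\psi)=0$, with zero conormal flux on the wall. Multiply by $\mathcal M\psi$, which is defined because $\mu=0$ for $z\ge0$, and integrate over $\{z<\sigma+\e\xi\}$. The result is
\begin{multline*}
\int\Big(d'(\psi_z\mathcal L_{p_0}-\mathcal L)-d\,\mathcal L_z+\mathcal L_p\cdot D(\mu\tilde\psi)\Big)dz\,dy\\
+\int_Ed\,\big(\mathcal L-\psi_z\mathcal L_{p_0}+\psi_z\nabla\xi\cdot\mathcal L_{p'}\big)\Big|_{z=\sigma+\e\xi}dy=0 .
\end{multline*}
As in Step 2, the first integral is at least $\int\Q_0D\psi\cdot D\psi-C\delta\|D\psi\|^2$. The bracket in the second integral equals $\frac12(-k_0\psi_z^2+k_1D'\psi\cdot D'\psi)+O(\delta)|D\psi|^2$. It is nonnegative for small $\delta$, since $k_0<0$ near $I$. Therefore $D\psi=0$, and Lemma \ref{upstream} is proved.\qed

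\end{document}
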